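# Fixed price one fails in rank one, and rank gradient depends on the chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bernoulli shift of every non-elementary hyperbolic group, and of every rank one lattice, has cost strictly greater than 1. Consequently, infinite hyperbolic Kazhdan groups and fundamental groups of finite-volume hyperbolic 3-manifolds never have fixed price. We also give an explicit finitely presented group with two residual normal chains, one of positive and one of zero rank gradient.

## 1. Introduction

For a countably infinite group $\Gamma$, let $\operatorname{cost}(\Gamma)$ be the infimum of the costs of its free probability measure preserving (p.m.p.) actions. Let $\operatorname{cost}^*(\Gamma)$ be the cost of the Bernoulli shift on $[0,1]^\Gamma$. The group has *fixed price* if all its free p.m.p. actions have the same cost. Tucker-Drob [TD], extending Abért and Weiss [AW], showed that $\Gamma$ has fixed price one if and only if $\operatorname{cost}^*(\Gamma)=1$.

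### Previous results

- Gaboriau [Ga2] proved $\operatorname{cost}(\Gamma)\ge 1+\beta_1^{(2)}(\Gamma)$. This gives nothing for Kazhdan groups or finite-volume hyperbolic 3-manifold groups, where $\beta_1^{(2)}=0$.
- Frączyk, Mellick and Wilkens [FMW] proved that lattices in higher rank semisimple real Lie groups have fixed price one.
- Hutchcroft and Pete [HP] proved that infinite Kazhdan groups have $\operatorname{cost}(\Gamma)=1$.
- An October 2026 preprint of OpenAI [OAI] gives a first group without fixed price. It is a specially constructed group with $\operatorname{cost}=1<\operatorname{cost}^*$; see the accounts in [DS, PW]. We do not use this result.

A *residual normal chain* in a finitely generated group $G$ is a decreasing sequence $(G_k)$ of finite-index normal subgroups with trivial intersection. Its *rank gradient* is $\lim_k (\operatorname{rank}G_k-1)/[G:G_k]$. Abért and Nikolov [AN] showed that this equals the cost of the associated profinite action minus one.

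The paper [DS], written after [OAI], records three questions as open: whether Kazhdan groups have fixed price one, whether few-relator random groups have fixed price, and whether rank gradient is independent of the residual normal chain. We answer all three negatively.

### New results

**Theorem A.**

1. Let $\Gamma$ be a hyperbolic group. There is $c>0$ such that $\operatorname{cost}^*(\Lambda)\ge 1+c$ for every subgroup $\Lambda\le\Gamma$ that is not virtually cyclic.
2. If $\Gamma$ acts properly, isometrically and with finite covolume on a rank one symmetric space of noncompact type, then $\operatorname{cost}^*(\Gamma)>1$.

**Corollary B.**

1. No infinite hyperbolic Kazhdan group has fixed price. Neither does any lattice in $\mathrm{Sp}(n,1)$, $n\ge2$.
2. No fundamental group of a finite-volume hyperbolic 3-manifold has fixed price.
3. A lattice in a connected noncompact simple Lie group with trivial centre has fixed price one if and only if the real rank is at least 2.
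4. A few-relator random group with $n\ge2$ generators and $m\ge n-1$ relators asymptotically almost surely does not have fixed price.
5. Some countable group has a free action of cost 1 and a Bernoulli shift of infinite cost. This answers a question in [TD, §7.2].

**Theorem C.** Let
$$G=\big\langle\, x_j\ (j\in\mathbb Z/101)\ \big|\ x_{-50i}x_{-49i}\cdots x_{-i}x_0=x_0x_ix_{2i}\cdots x_{50i}\ \ (i\ne0)\,\big\rangle .$$
This group is hyperbolic and free-by-cyclic. If $H<G$ is a proper finite-index subgroup whose Schreier graph has Cheeger constant $h$, then
$$\operatorname{rank}H-1\ \ge\ 10^{-7}\min(h,1)\,[G:H].$$
The group $G$ has a residual normal chain of positive rank gradient and another of rank gradient zero.

In particular, rank gradient need not equal $\beta_1^{(2)}$, even for finitely presented groups. We do not decide whether the infimal cost always equals $1+\beta_1^{(2)}$, nor do we compute rank gradients of rank one lattices.

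### Method and credit

Starting from a cheap graphing, we add triangles continuously. A counting argument shows that the resulting complexes have few bottlenecks of a certain kind. The region without bottlenecks branches like a tree, which a small subset of a Bernoulli shift cannot do at most of its points. Its measure therefore cannot cross a certain interval, and it stays small throughout.

The counting argument is a measured form of the Kneser–Dunwoody finiteness argument for tracks [Du]. The property of small sets is a variant of a theorem of Frączyk [Fr]; we prove it directly with a discrete Föllmer drift (compare [Le]). Playing a closure process against expansion appears in [OAI, BGV]. The proof of Theorem C is independent of the rest. It uses Stallings folds, the moves of Arzhantseva and Ol'shanskii [AO], and Wise's sectional curvature [W2].

## 2. The centre inequality

In §§2–5 we fix a bounded-degree Borel graph on a standard probability space $(X,\mu)$. We assume that it generates a p.m.p. equivalence relation $\mathcal R$ with infinite classes. All sets and choices are Borel; the choices we make are possible by the Lusin–Novikov theorem.

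Let $d$ be the path metric and $b(r)$ the largest size of a ball of radius $r$. The $r$-neighbourhood of a set $A$ has measure at most $b(r)\mu(A)$.

Write $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. We assume that, for some integer $\delta\ge1$, every class satisfies
$$(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-\delta. \tag{H}$$
The product $(x|y)_z$ does not increase when $x$ moves towards $z$ along a geodesic. We also use the identities
$$(x|y)_z+(z|y)_x=d(x,z), \tag{1}$$
$$d(x,z)-(y|w)_x=(x|y)_z+(x|w)_z-(y|w)_z. \tag{2}$$
If $(x|y)_p\le r$ and $(x|y)_q\le r$, then (1) and (H) give $(p|q)_x\ge\min\{d(x,p),d(x,q)\}-r-\delta$. Equivalently,
$$d(p,q)\le|d(x,p)-d(x,q)|+2r+2\delta. \tag{3}$$

A point $z$ is a *centre* of three distinct points if they can be labelled $x,y,w$ so that $(x|y)_z=0$ and $(x|w)_z,(y|w)_z\le2\delta$. By (2) and (H), the point of a geodesic $[x,y]$ at distance $\lfloor (y|w)_x\rfloor$ from $x$ is a centre. By (2) and (3), we also have:

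> (∗) If all three pairwise products at $p$ are at most $r$, there is a centre within distance $4r+3\delta$ of $p$.

For a subrelation $\mathcal H\subseteq\mathcal R$, let $\operatorname{Cen}(\mathcal H)$ be the set of centres of triples of $\mathcal H$-equivalent points. For a graph $E$ put $|E|=\frac12\int\deg_E\,d\mu$. Then $\operatorname{cost}(\mathcal H)$ is the infimum of $|E|$ over graphs generating $\mathcal H$. Singleton classes are allowed.

We need one hypothesis, which says that small sets are almost amenable.

> **(SA)** For every $D$ there is $\alpha>0$ such that every $S\subseteq X$ with $0<\mu(S)\le\alpha$ admits probability measures $\xi_z$ on $[z]_{\mathcal R}$, for $z\in S$, with
> $$\int_S\ \sum_{q\in S,\ d(z,q)\le D}\|\xi_z-\xi_q\|_1\,d\mu(z)\le\mu(S).$$

**Theorem 2.1.** Assume (H) and (SA). There is $C$ such that every subrelation $\mathcal H\subseteq\mathcal R$ satisfies
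$$\mu(\operatorname{Cen}(\mathcal H))\le C\operatorname{cost}(\mathcal H).$$

## 3. Counting tracks

A *complex* $K$ consists of a set of *edges* and a set of *triangles*. Edges are pairs of distinct $\mathcal R$-equivalent points, at uniformly bounded distance. Triangles are triples whose three sides are edges. Let $V(K)$ be the set of endpoints of edges.

A *cocycle* is an antisymmetric function on the oriented edges in one $\mathcal R$-class that sums to zero around every triangle. The square-summable cocycles form a Hilbert $\mathcal R$-module $Z^1(K)$.

We use two standard facts about von Neumann dimension (see [Ga2]). First, dimension is the integral of the diagonal of the orthogonal projection. In particular, $\dim\ell^2(P)=\mu(P)$ for $P\subseteq X$, and $\dim\ell^2(E)=|E|$ for an edge set $E$. Second, rank–nullity holds for bounded module maps.

If a cocycle takes values in $\{0,\pm1\}$, every triangle has zero or two sides in its support. A nonzero such cocycle is a *track* if its support is connected, where two edges are adjacent when they lie in a common triangle. The restriction of a $\{0,\pm1\}$-valued cocycle to a component of its support is a track.

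Put $\rho=8\delta$. A track $c$ is *pinned at $z$* if $(x|y)_z\le\rho$ for every edge $xy$ of its support. If $c$ is pinned somewhere, then its support and the set of points at which it is pinned are both finite. In that case choose two such points at maximal distance, possibly equal, depending only on the support. Call them the *ends* of $c$. Let $F(K)$ be the set of all ends.

**Proposition 3.1.** $\mu(F(K))\le 6\,b(6\rho)\dim Z^1(K)$.

*Proof.* Take a maximal subset of $F(K)$ whose points are more than $6\rho$ apart. For each of its points $z$, choose a track $c_z$ with end $z$. Each support is chosen at most twice. So we can pass to a subset $P$ on which the supports are distinct and
$$\mu(P)\ge\mu(F(K))/(2b(6\rho)).$$
We show that $\dim Z^1(K)\ge\mu(P)/3$.

*Ordering the tracks.* For an oriented edge $xy$, let $P(x,y)$ list the points $z\in P$ with $c_z(x,y)\ne0$, in increasing order of $d(x,z)$. By (3), consecutive values of $d(x,z)$ differ by more than $3\rho$. Since $0\le d(x,z)+d(z,y)-d(x,y)\le2\rho$, the list $P(y,x)$ is the reverse of $P(x,y)$.

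Let $xyw$ be a triangle. Each $z\in P(x,y)$ belongs to exactly one of $P(x,w)$ and $P(y,w)$. By (2), $d(x,z)\le (y|w)_x+2\rho$ in the first case, and $d(x,z)\ge(y|w)_x-\rho$ in the second. Hence:

> (†) The common elements of $P(x,y)$ and $P(x,w)$ form the same initial segment of both lists. They satisfy $c_z(x,y)=c_z(x,w)$.

*Regions.* Give each $z\in P$ two *banks*, $(z,-)$ and $(z,+)$. If $c_z(x,y)=1$, say that along this edge $(z,-)$ faces $x$ and $(z,+)$ faces $y$. If $z$ is first in $P(x,y)$, call its bank facing $x$ *outer*. If $z'$ immediately follows $z$ in $P(x,y)$, join the bank of $z$ facing $y$ to the bank of $z'$ facing $x$. The components of this graph on banks are the *regions*.

A region with no outer bank contains at least three banks. Indeed, along every edge of $c_z$, a non-outer bank of $z$ is joined to a bank of another point. If the region had exactly two banks, belonging to $z$ and $z'$, each of the supports of $c_z$ and $c_{z'}$ would contain the other. This contradicts the choice of $P$.

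*The dimension count.* Consider the bounded map $A:\ell^2(P)\to Z^1(K)$ given by $Aa=\sum_z a_zc_z$. Let $a\in\ker A$. If a bank $\beta$ of $z$ faces $x$ along $xy$, put
$$\varphi(\beta)=\sum_{q<z\text{ in }P(x,y)}a_qc_q(x,y)=\sum_{q\le z\text{ in }P(y,x)}a_qc_q(y,x).$$
The two sums agree because $Aa=0$. Suppose we move across a triangle $xyw$ to its other side in the support of $c_z$. By (†), the first sum is unchanged if that side is $xw$, and the second is unchanged if it is $wy$. The support is connected, so $\varphi(\beta)$ is well defined.

The function $\varphi$ is constant on regions and zero on outer banks. The map $a\mapsto\varphi$ is bounded into $\ell^2(P\times\{\pm\})$, because edge lengths are bounded. It is injective, because $\varphi(z,+)-\varphi(z,-)=a_z$.

Being square-summable, $\varphi$ vanishes on infinite regions. So it is constant on regions and supported on finite regions of size at least three. Such functions form a module of dimension at most $\frac13\cdot2\mu(P)$. Thus $\dim\ker A\le\frac23\mu(P)$, and rank–nullity finishes the proof. ∎

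## 4. Loose points branch

Fix a complex $K$. Write $F=F(K)$ and $V=V(K)$, and put $L=50\delta$.

**Lemma 4.1.** Suppose $d(z,F)>100\delta$. Let $c$ be a track pinned at a point $p$ with $d(p,z)\le L$, and suppose $c$ contains an edge $xy$ with $(x|y)_z\le4\delta$. Then:

1. $c$ is pinned at $z$;
2. if a triangle has two sides in $c$, its third side $uv$ satisfies $(u|v)_z>\rho$.

*Proof.* Put $h=d(x,\cdot)$, and let $a,a'$ be the ends of $c$, with $h(a)\le h(a')$. By (3), the distance between any two of $a,a',p,z$ exceeds the absolute difference of their $h$-values by at most $18\delta$.

Maximality of $d(a,a')$ gives $h(a)-18\delta\le h(p)\le h(a')+18\delta$. Hence $h(a)-68\delta\le h(z)\le h(a')+68\delta$. But $h(z)$ differs from both $h(a)$ and $h(a')$ by more than $82\delta$. So it lies between them, and therefore $(a|a')_z\le18\delta$.

Put $A=\{v:(v|a)_z>90\delta\}$ and $A'=\{v:(v|a')_z>90\delta\}$. By (H) these sets are disjoint, and two points of the same set have product greater than $89\delta$ at $z$.

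Since $c$ is pinned at $a$, (H) shows that each edge of $c$ has an endpoint $v$ with $(v|z)_a\le9\delta$. By (1), $v\in A$. Likewise it has an endpoint in $A'$. So every edge of $c$ joins $A$ to $A'$, which proves part 2.

Finally, let $x'y'$ be an edge of $c$, with $x'$ in the same set as $x$. Two applications of (H) give
$$4\delta\ge(x|y)_z\ge\min\{(x|x')_z,(x'|y')_z,(y'|y)_z\}-2\delta .$$
Thus $(x'|y')_z\le6\delta$, which proves part 1. ∎

An edge $xy$ is *loose at $z$* if $(x|y)_z\le4\delta$ and it lies in no track pinned at $z$. Define
$$S(K)=\{z:\text{ some edge }xy\text{ with }(x|y)_z\le\delta\text{ is loose at }z\}.$$
Lemma 4.1(2) immediately gives the following.

**Corollary 4.2.** Every centre of a triangle of $K$ lies in $S(K)$ or within $100\delta$ of $F$.

A point $z$ of a set $S$ is *branching* if there are $z_1,z_2,z_3\in S$ with $d(z,z_i)=L$ and $(z_i|z_j)_z\le10\delta$ for $i\ne j$.

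**Lemma 4.3.** Every $z\in S(K)$ with $d(z,F\cup V)>100\delta$ is a branching point of $S(K)$.

*Proof.* We begin with two observations.

(a) *If $xy$ is loose at $z$, and $z'$ is at distance $L$ from $z$ on a geodesic $[z,x]$, then $z'\in S(K)$.* Indeed, $(y|z)_{z'}=L-(y|z')_z\ge46\delta$ and $(x|z)_{z'}=0$. So (H) gives $(x|y)_{z'}\le\delta$. By Lemma 4.1(1), a track containing $xy$ and pinned at $z'$ would be pinned at $z$. Hence $xy$ is loose at $z'$.

(b) *If one side of a triangle is loose at $z$, so is every side with product at most $4\delta$ at $z$.* Otherwise such a side lies in a track pinned at $z$. That track omits the loose side, contradicting Lemma 4.1(2).

Now choose an edge $x_0y_0$ that is loose at $z$, with $(x_0|y_0)_z\le\delta$. Put
$$A=\{v:(v|x_0)_z>10\delta\},\qquad B=\{v:(v|y_0)_z>10\delta\}.$$
Then $x_0\in A$ and $y_0\in B$. By (H), the sets are disjoint and every edge from $A$ to $B$ has product at most $3\delta$ at $z$. Let $\mathcal L$ be the set of edges from $A$ to $B$ that are loose at $z$.

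Suppose that every triangle with a side in $\mathcal L$ has all its vertices in $A\cup B$. By (b), each such triangle has exactly two sides in $\mathcal L$. The function equal to 1 on the edges of $\mathcal L$, oriented from $A$ to $B$, and zero off $\mathcal L$ is then a cocycle. The component of $x_0y_0$ is a track pinned at $z$, a contradiction.

So there is a triangle $xyw$ with $xy\in\mathcal L$ and $w\notin A\cup B$. By (H), one of $xw,yw$ has product at most $4\delta$ at $z$, and by (b) it is loose. Thus $x_0,y_0,w$ are endpoints of edges loose at $z$, and their pairwise products at $z$ are at most $10\delta$. Apply (a) in these three directions. ∎

## 5. Proof of Theorem 2.1

**Lemma 5.1.** There are $\alpha>0$ and $C_0$ such that every $S$ with $\mu(S)\le\alpha$ satisfies
$$\mu(S)\le C_0\,\mu\{z\in S: z\text{ is not branching}\}.$$

*Proof.* Fix a point $o$ in a class and put $h=d(o,\cdot)$. For $z,p\in S$, call $p$ an *$o$-child* of $z$ if $d(z,p)=L$ and $(o|p)_z\le11\delta$. In that case
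$$h(p)\ge h(z)+28\delta,\qquad (z|p)_o\ge h(z)-11\delta.$$
By induction and (H), every $o$-descendant $q$ of $z$, including $z$ itself, satisfies
$$(z|q)_o\ge h(z)-12\delta. \tag{4}$$

By (H), a branching point $z$ has two $o$-children $p,p'$ with $(p|p')_z\le10\delta$. They have no common descendant. Otherwise (4) and (H) would give $(p|p')_o\ge h(z)+15\delta$, whereas $(p|p')_o\le h(z)+(p|p')_z$. So if all points of $S$ within $nL$ of $z$ are branching, then $z$ has at least $2^n$ descendants in generation $n$.

Conversely, an $n$th-generation ancestor $z$ of $q$ satisfies $d(z,q)\le nL$, and $(o|q)_z\le12\delta$ by (4). By (3), there are at most $N_n=(nL+1)b(26\delta)$ such ancestors.

Fix $n$ with $2^n\ge2(N_n+1)$, and take $\alpha$ and $\xi$ from (SA) with $D=nL$. Let $S_0$ consist of the points of $S$ at distance greater than $D$ from all non-branching points of $S$. Send from $z\in S$ to $q\in S$ the mass
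$$\xi_z\{o: q\text{ is an $n$th-generation $o$-descendant of }z\}.$$
Each point of $S_0$ sends at least $2^n$. Each $q$ receives at most $N_n+\sum_{z\in S,\,d(z,q)\le D}\|\xi_z-\xi_q\|_1$. The mass transport principle gives $2^n\mu(S_0)\le(N_n+1)\mu(S)$, so $\mu(S_0)\le\mu(S)/2$. Take $C_0=2b(D)$. ∎

*Proof of Theorem 2.1.* Let $E$ generate $\mathcal H$, and put $r=|E|$. Choose $\theta:X\to[0,1)$ with uniform distribution. We define an increasing family of complexes $K_t$, $t\ge0$, starting from $K_0=\emptyset$.

Given $K_n$, the *candidates* are the edges of $E$ of length at most $n+1$ and the triples with at least two sides in $K_n$. For $0\le t\le1$, form $K_{n+t}$ by adding every candidate that has a vertex with $\theta<t$. A triple is added as a triangle, together with its sides.

Every triple of distinct $\mathcal H$-equivalent points eventually becomes a triangle. All vertices are endpoints of edges of $E$, so $\mu(V(K_t))\le2r$. By induction, a cocycle on $K_t$ is determined by its values on the edges that belong to $E$. Hence $\dim Z^1(K_t)\le r$.

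Put $s(t)=\mu(S(K_t))$. Proposition 3.1 and Lemmas 4.3 and 5.1 give a constant $C_1$, independent of $E$ and $t$, such that
$$s(t)\le\alpha\ \Longrightarrow\ s(t)\le C_1r. \tag{5}$$

For $t\in[n,n+1]$, edge lengths are uniformly bounded. Membership of $z$ in $S(K_t)$ therefore depends only on the part of $K_t$ within some distance $D_n$ of $z$. It follows that $|s(t)-s(t')|\le b(D_n)|t-t'|$ on this interval. So $s$ is continuous, and $s(0)=0$.

If $C_1r<\alpha$, then (5) and continuity give $s(t)\le C_1r$ for all $t$. By Corollary 4.2 and Proposition 3.1, the centres of triangles of $K_t$ form a set of measure at most $(C_1+6b(100\delta)b(6\rho))r$. These sets increase to $\operatorname{Cen}(\mathcal H)$.

If $C_1r\ge\alpha$, then $\mu(\operatorname{Cen}(\mathcal H))\le1\le C_1r/\alpha$. Taking the infimum over $E$ proves the theorem. ∎

## 6. Bernoulli shifts

**Lemma 6.1.** Let $X$ be the Bernoulli shift of a countably infinite group $\Gamma$, and let $\varepsilon>0$. If $\mu(S)>0$ is small enough, there are probability measures $\xi_x$ on $\Gamma x$, for $x\in S$, such that
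$$\int_{S\cap gS}\|\xi_x-\xi_{g^{-1}x}\|_1\,d\mu\le\varepsilon\mu(S)\qquad\text{for all }g\in\Gamma.$$

*Proof.* Identify $X$ with $\{\pm1\}^I$, where $I=\Gamma\times\mathbb N$. By approximation we may assume that $S$ depends on finitely many coordinates. Put $s=\mu(S)<1$.

Fix a linear order on $I$. For a nonempty set $A$ depending on finitely many coordinates, and $x\in A$, put
$$u_i^A(x)=\mathbb E\big[x_i\mid A,\ (x_j)_{j<i}\big].$$
The vector $u^A(x)\in\ell^2(I)$ has finite support. The product rule for conditional probabilities gives
$$\prod_i(1+x_iu_i^A)=1/\mu(A)\quad\text{on }A. \tag{6}$$

First, $u^S$ is usually large. Conditioned on $S$, the partial products of $(1+x_iu_i^S)/(1+(u_i^S)^2)$ form a martingale of mean one. By (6), $\int_Se^{-\|u^S\|^2}d\mu\le s^2$. With $T^2=\frac12\log(1/s)$, we get
$$\mu\{x\in S:\|u^S\|\le T\}\le s^{3/2}. \tag{7}$$

Second, let $A\subseteq S$. The relative entropy of $\mu(\cdot|A)$ with respect to $\mu(\cdot|S)$ is $\log(s/\mu(A))$. The chain rule and Pinsker's inequality give
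$$\int_A\|u^A-u^S\|^2d\mu\le2\mu(A)\log\frac{s}{\mu(A)}\le s .$$
If $A=S\cap gS$ is nonempty, apply this inside both $S$ and $gS$. By Cauchy–Schwarz,
$$\int_{S\cap gS}\|u^S-u^{gS}\|\,d\mu\le2s. \tag{8}$$

By (6), $u^S\neq0$, so $p_i^S=(u_i^S)^2/\|u^S\|^2$ is a probability vector. It satisfies $\|p^S-p^{gS}\|_1\le4\|u^S-u^{gS}\|/\|u^S\|$. So (7) and (8) give
$$\int_{S\cap gS}\|p^S-p^{gS}\|_1\,d\mu\le(2\sqrt s+8/T)\,s .$$

Now order $I$ by independent uniform labels. Let $\xi_x^S(h^{-1}x)$ be the expectation of $\sum_np^S_{(h,n)}(x)$ over this order. Its law is $\Gamma$-invariant, so $\xi^S_{g^{-1}x}=\xi_x^{gS}$. Since $2\sqrt s+8/T\to0$ as $s\to0$, the lemma follows. ∎

We use Gaboriau's induction formula [Ga1]. If a relation $\mathcal S$ preserves a finite measure $\nu$ on $Y$, and $W$ meets almost every class, then
$$\operatorname{cost}(\mathcal S|_W)-\nu(W)=\operatorname{cost}(\mathcal S)-\nu(Y). \tag{9}$$
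Both costs here are computed with $\nu$, without normalising.

**Proof of Theorem A(1).** Give the Bernoulli shift $X$ of $\Gamma$ its Schreier graph for a finite generating set. For almost every $x$, the map $\gamma\mapsto\gamma^{-1}x$ is an isometry onto the orbit. So (H) holds, and Lemma 6.1 gives (SA).

Choose infinite-order elements $g_1,g_2,g_3\in\Lambda$ with distinct attracting points in $\partial\Gamma$. By (∗), some $h\in\Gamma$ is a centre of $(g_1^m,g_2^m,g_3^m)$ for infinitely many $m$. By (H), $(g_i^k|g_j^l)_h\le4\delta$ for $i\ne j$ and all large $k,l$.

Let $W\subseteq X$ have positive measure. Let $\mathcal H$ be the restriction of the $\Lambda$-orbit relation to $W$, extended by singletons. Each $g_i$ acts ergodically. So for almost every $x$ there are arbitrarily large $k_i$ with $g_i^{-k_i}x\in W$. By (∗), $h^{-1}x$ lies within $19\delta$ of $\operatorname{Cen}(\mathcal H)$. Hence $\mu(\operatorname{Cen}(\mathcal H))\ge1/b(19\delta)$.

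The action of $\Lambda$ on $X$ is isomorphic to its own Bernoulli shift. Theorem 2.1 and (9) give
$$\operatorname{cost}^*(\Lambda)-1+\mu(W)\ge\frac1{C\,b(19\delta)}.$$
Let $\mu(W)\to0$. ∎

**Proof of Theorem A(2).** Let $\mathbb H$ be the symmetric space, $(o_n)_{n\ge0}$ a dense sequence in it, and $X$ the Bernoulli shift of $\Gamma$. Give $X\times\mathbb N$ the product $\nu$ of $\mu$ with counting measure, and the relation with classes $\Gamma x\times\mathbb N$. Place $(\gamma^{-1}x,n)$ at $\gamma o_n$. This defines a pseudometric on each class. Identify $X$ with $X\times\{0\}$.

Choose a maximal 1-separated Borel set $Z$, treating $n=0,1,\dots$ in turn. The open balls of radius $1/2$ about its points are disjoint. Integrating over a fundamental domain gives $\nu(Z)\operatorname{vol}(B_{1/2})\le\operatorname{vol}(\Gamma\backslash\mathbb H)<\infty$.

Join points of $Z$ at distance at most 5. This graph has bounded degree and its components are uniformly quasi-isometric to $\mathbb H$, so (H) holds. Let $\pi:Z\to X$ and $\pi':X\to Z$ be nearest-point maps.

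We check (SA), measuring $D\ge1$ in $\mathbb H$. Put $t(x,n)=d_{\mathbb H}(o_n,\Gamma o_0)$. By the thick–thin decomposition, there is $T_0$ such that the points of $\mathbb H$ farther than $T_0$ from $\Gamma o_0$ lie in an invariant family of disjoint open horoballs with amenable stabilisers.

Given $S\subseteq Z$ and an integer $k$, choose $T\in\{T_0+3Dj:1\le j\le k\}$ with
$$\nu\{z\in S:|t(z)-T|\le D\}\le\nu(S)/k .$$
There are three kinds of $D$-close pairs in $S$.

- *Pairs crossing the level $T$.* These contribute $O_D(\nu(S)/k)$ to the integral in (SA).
- *Pairs above $T$.* These lie in a common horoball. The relation of lying in a common horoball is hyperfinite, by the Ornstein–Weiss theorem for the stabilisers. Above $T$, let $\xi_z$ be uniform on the class of $z$ in a large finite subrelation. The contribution is then arbitrarily small.
- *Pairs with $t\le T$.* Here $\pi$ has bounded fibres, and it sends $D$-close points to points differing by an element of a fixed finite subset of $\Gamma$. The bounds depend only on $D$ and $k$. Apply Lemma 6.1 to $\pi(S\cap\{t\le T\})$, and assign to $z$ the measure $\pi'_*\xi_{\pi(z)}$. The contribution is $o(\nu(S))$ as $\nu(S)\to0$.

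Taking $k$ large and then $\nu(S)$ small proves (SA).

Finally, choose three loxodromic elements with distinct attracting points and argue as in part (1). For any $W\subseteq X$ of positive measure, almost every point of $\pi'(X)$ lies within a bounded distance of a centre of three points of $\pi'(W)$. The bound does not depend on $W$. By Theorem 2.1, applied after normalising $\nu|_Z$, the cost of the relation restricted to $\pi'(W)$ is at least a fixed $c>0$. Apply (9) inside $X\cup Z$ to the sets $X$ and $\pi'(W)$. It shows that this cost is at most $\operatorname{cost}^*(\Gamma)-1+\mu(W)$. Let $\mu(W)\to0$. ∎

**Proof of Corollary B.** By Theorem A, for parts 1, 2 and 4 it suffices to know that the infimal cost is 1.

For part 1 this is [HP]. For part 4 it is [DS, Theorem A], and these groups are asymptotically almost surely non-elementary hyperbolic. For part 2, the manifold virtually fibres over the circle [Ag, W3]. A group with an infinite, finitely generated normal subgroup of infinite index has cost 1, and this passes to finite-index overgroups [KM, §§34–35].

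Part 3 combines Theorem A(2) with [FMW].

For part 5, take a finitely generated group $G$ with $\operatorname{cost}^*(G)>1$, a free action $Y$ of cost 1, and an infinite cyclic subgroup $J$. The group of Theorem C has these properties, by Theorem A and [AN]. Let $\Delta$ be the free product of countably many copies of $G$ amalgamated over $J$.

Let $\Delta$ act on $Y\times[0,1]^\Delta$, using the folding map $\Delta\to G$ on the first factor. Each copy of $G$ acts with cost 1, and their orbit relations share an aperiodic subrelation. Their join therefore has cost 1 [KM, §23].

On the other hand, $\Delta\cong G*_J\Delta$. If $\operatorname{cost}^*(\Delta)$ were finite, Gaboriau's formula for amalgams over hyperfinite relations [Ga1] would give
$$\operatorname{cost}^*(\Delta)=\operatorname{cost}^*(G)+\operatorname{cost}^*(\Delta)-1,$$
which is impossible. ∎

## 7. Proof of Theorem C

### The presentation

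The relators have length 102. Let $\Theta$ be the link of the vertex of the presentation complex. Its 202 vertices are the initial ends $a^-$ and terminal ends $a^+$ of the generators $x_a$. Its edges are:

- $a^+b^-$ for $b\ne\pm a$, coming from the subwords $x_ax_b$;
- $0^+a^+$ and $0^-a^-$ for $a\ne0$.

Each occurs exactly once, because 101 is prime. So $\Theta$ is a simple graph with 10200 edges and minimum degree 100. In particular, pieces have length one, and $G$ is torsion-free and hyperbolic. Greendlinger's lemma [LS, Theorem V.4.4] gives:

> (G) A nonempty reduced word that is trivial in $G$ contains 99 consecutive letters of a cyclic permutation of a relator or its inverse.

Thus $x_1,x_2$ generate a free group of rank two, and $G$ is non-elementary.

Let $\psi:G\to\mathbb Z$ send every generator to 1, and put $y_{a,k}=x_0^kx_ax_0^{-k-1}$ for $a\ne0$. These elements generate $F=\ker\psi$, with relations
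$$y_{-50i,k}\,y_{-49i,k+1}\cdots y_{-i,k+49}=y_{i,k+1}\cdots y_{50i,k+50}.$$
For $k\ge0$, use these to eliminate the generators of level $k+50$. For $k<0$, use them to eliminate those of level $k$. This shows that $F$ is free of rank 5000.

For a subgraph $\Theta'\subseteq\Theta$ with $v$ vertices and $e$ edges, put $\kappa(\Theta')=e-51(v-2)$. Then $\kappa(\Theta)=0$.

**Lemma 7.1.** If $\Theta'\ne\Theta$ has $v\ge3$ vertices, $j$ of which have degree one, then $\kappa(\Theta')\le-1-7j$.

*Proof.* We first show $\kappa(\Theta')\le-1$. The graph $\Theta$ is the union of a bipartite graph and a forest, so $e\le v^2/4+v$. This is less than $51(v-2)$ for $3\le v\le197$. If $v=202-s$ with $1\le s\le4$, at least $100s-\binom s2>51s$ edges are missing. If $v=202$, at least one edge is missing.

If $v-j\ge3$, delete the vertices of degree one and apply this bound to get $\kappa(\Theta')\le-1-50j$. Otherwise $\Theta'$ is a forest, and $\kappa(\Theta')\le101-50v\le-1-7v$. ∎

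### The rank bound

Let $H$ have index $N$ and rank $r$. Note that $r\ge2$. Let $\Sigma$ be its Schreier graph, so that $h=\min\{|\partial A|/|A|:0<|A|\le N/2\}$, where $\partial A$ is the edge boundary. Put $\eta=\min(h,1)$. Suppose for a contradiction that
$$r-1<10^{-7}\eta N. \tag{10}$$

For a graph $Y$ immersed in $\Sigma$, form a complex $\hat Y$ by attaching one 2-cell along each closed lift of each relator. Every vertex link of $\hat Y$ is a subgraph of $\Theta$, and $\pi_1\hat\Sigma=H$.

Call $Y$ *admissible* if:

- it is finite and connected, with minimum valence at least two;
- $\pi_1\hat Y$ is generated by $r$ elements;
- $\pi_1\hat Y\to\pi_1\hat\Sigma$ is onto.

Folding and pruning a wedge of $r$ generating loops gives an admissible graph with $b_1(Y)\le r\le N/2$. Here $b_1(Y)$ is the first Betti number of the graph, not of $\hat Y$.

A *branch vertex* is one of valence at least three. A vertex is *deep* if its distance from every branch vertex exceeds two. Call $Y$ *optimal* if it has the fewest deep vertices among admissible graphs with $b_1\le N/2$.

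Since $H$ is not cyclic, an admissible graph has branch vertices, and they divide it into arcs. Call an arc *covered* if one of its interior vertices carries a corner of a 2-cell. Since links are simple, a covered arc is traversed exactly once by exactly one 2-cell. Each of its two ends therefore has degree one in the link of a branch vertex.

**Step 1. In an optimal graph, covered arcs have length at most 15.**

Suppose a covered arc has length at least 16. Removing its interior and its 2-cell is a deformation retraction of $\hat Y$. If this creates a vertex of valence one, prune the arc ending there. The result is admissible and has smaller $b_1$.

At least 11 deep vertices have been removed. At most two surviving vertices have ceased to be branch vertices, and each accounts for at most five new deep vertices. This contradicts optimality.

**Step 2. An optimal graph satisfies $b_1(Y)+1\le N/2$.**

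Call a branch vertex *full* if its link is $\Theta$, and *singular* otherwise. Let $f$ and $s$ be the numbers of full and singular vertices. Counting cells gives
$$102\,\chi(\hat Y)=\sum_v\kappa(\operatorname{Lk}v).$$

A vertex of valence two contributes 1 if it lies inside a covered arc, and 0 otherwise. By Step 1, a covered arc contributes at most 14. Charge 7 to each of its ends. These ends lie at singular vertices, so Lemma 7.1 gives $102\chi(\hat Y)\le-s$. Since $\chi(\hat Y)\ge1-r$,
$$s\le102(r-1).$$
Counting valences gives $100f\le b_1(Y)-1\le100(f+s)$. In particular $f\le N/2$.

Let $m(u)$ be the number of full vertices above $u\in\Sigma$. An edge at a full vertex lies on at least 100 sides of 2-cells, so its other endpoint is full or singular. The sum of $|m(u)-m(u')|$ over the edges $uu'$ of $\Sigma$ is at most the number of edges of $Y$ with exactly one full endpoint. This is at most $202s$.

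The support of $m$ has size at most $N/2$. Applying the definition of $h$ to the sets $\{m\ge k\}$ and summing over $k\ge1$ gives $hf\le202s$. By (10),
$$b_1(Y)+1\le2+10200(r-1)(1+202/h)\le3\cdot10^6\,(r-1)/\eta\le N/2.$$

**Step 3. Completions preserve optimality.**

Suppose a path in $Y$ reads 98 consecutive letters of a cyclic permutation of a relator or its inverse. Attach a path of four edges that closes it to a relator loop, and then fold. Call the resulting immersed graph $Y'$ a *completion* of $Y$.

Every vertex still has two distinct outgoing labels. The new loop bounds a 2-cell, so $\pi_1\hat Y\to\pi_1\hat Y'$ is onto. Hence $Y'$ is admissible. Also $b_1(Y')\le b_1(Y)+1\le N/2$ by Step 2.

Branch vertices of $Y$ map to branch vertices, so non-deep vertices map to non-deep vertices. A vertex outside the image of $Y$ lies within distance two of that image. Its nearest point in the image has two edge-ends in the image and one outside it, so that point is a branch vertex. Thus the number of deep vertices does not increase, and $Y'$ is optimal.

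**Step 4. Completions can create any missing edge.**

Suppose that $y\in Y$ has no outgoing edge labelled $a$, where $a$ is a generator or its inverse. Choose $k\ge1$ such that $a^k$ labels a loop in $\Sigma$ at the image of $y$. By admissibility, some loop at $y$ has a reduced label $w$ equal to $a^k$ in $G$.

The word $a^{-k}w$ is nonempty, reduced and trivial in $G$. No cyclic permutation of a relator contains the square of a letter. So by (G), $w$ contains 98 consecutive relator letters. Complete along this subpath, replace it by the other four edges, and reduce. This gives a shorter loop with the same value in $G$.

We can repeat this as long as the edge labelled $a$ is missing at the image of $y$. Since the length decreases, that edge appears after finitely many completions.

**Conclusion.** Start with an optimal graph. By Step 4, finitely many completions produce a graph with a vertex of valence 202 above every vertex of $\Sigma$. This graph has $b_1>100N$. By Step 3 it is optimal, so $b_1\le N/2$. This contradiction proves the rank bound.

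### The two chains

By [W1, Ag, HW], the small cancellation group $G$ is virtually special, and hence linear over $\mathbb Z$. It has no nontrivial solvable normal subgroup. Dividing its Zariski closure by the solvable radical therefore gives an embedding $G\le\mathrm{GL}_d(\mathbb Z[1/q_0])$ whose Zariski closure has semisimple identity component.

Salehi Golsefidy and Varjú [SV, Theorem 1] proved the following. If the Zariski closure of a finitely generated subgroup of $\mathrm{GL}_d(\mathbb Z[1/q_0])$ has perfect identity component, then its Cayley graphs modulo the square-free integers coprime to $q_0$ form an expander family.

Let $G_k$ be the kernel of reduction modulo the product of the first $k$ primes not dividing $q_0$. This is a residual normal chain with Cheeger constants bounded away from zero. By the rank bound, its rank gradient is positive.

Now put $G_k'=G_k\cap\psi^{-1}(k!\,\mathbb Z)$. This is also a residual normal chain. Let $i_k=[F:F\cap G_k]$. The group $G_k'$ has the normal subgroup $F\cap G_k$ with infinite cyclic quotient, so
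$$\operatorname{rank}G_k'-1\le5000\,i_k,\qquad [G:G_k']\ge k!\,i_k .$$
Hence $(G'_k)$ has rank gradient zero. ∎
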